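\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Hcb}{\mathrm{H}^2_{\mathrm{cb}}}
\def\L{\Lambda}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Prob}{Prob}

\title[Twisted model sets]{Twisted model sets: \\ Meyer's theorem in all locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

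\begin{abstract}
We describe, up to commensurability, the approximate lattices of an arbitrary second countable locally compact group. In an amenable group they are model sets, by Machado's extension of Meyer's theorem. We remove the amenability assumption. Every approximate lattice, uniform or not, is commensurable to a model set twisted by a bounded continuous $2$-cocycle of the closed subgroup it generates, and it is commensurable to an ordinary model set exactly when the class of that cocycle vanishes. We deduce Meyer's theorem for new families of groups, and we show that it fails in the automorphism group of every regular tree of degree at least three.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An \emph{approximate subgroup} of a group is a symmetric subset $\L$ containing $e$ such that finitely many left translates of $\L$ cover $\L^2$ \cite{Tao}. Two subsets are \emph{commensurable} if each is covered by finitely many left translates of the other. An \emph{approximate lattice} in a locally compact group $G$ is a uniformly discrete approximate subgroup $\L$ such that $G=\L\F$ for a Borel set $\F$ of finite Haar measure. It is \emph{uniform} if $\F$ can be taken compact \cite{BH,Hru}.

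The basic examples are the \emph{model sets}. One takes a lattice in a product $G\times H$, keeps the points whose second coordinate lies in a symmetric relatively compact neighbourhood of $e$, and projects them to $G$. Following \cite{Mac1}, a \emph{good model} of an approximate subgroup $\L$ is a homomorphism $\phi$ from $\langle\L\rangle$ to a locally compact group such that $\phi(\L)$ is relatively compact and $\L$ contains the preimage of a neighbourhood of $e$. An approximate subgroup commensurable to one with a good model is a \emph{Meyer subset}. An approximate lattice is a Meyer subset if and only if it is contained in and commensurable to a model set \cite[Prop.~1.1]{Mac1}.

Meyer \cite{Mey} proved that approximate lattices in abelian groups are Meyer subsets, and Bj\"orklund and Hartnick asked about other groups \cite[Problem~1]{BH}. Machado gave a positive answer for amenable groups \cite[Thm.~1.7]{Mac1}. Hrushovski \cite{Hru} did so for semi-simple algebraic groups, and also found the first counter-example. Machado then described all approximate lattices in finite products of linear algebraic groups over local fields of characteristic zero \cite{Mac2}. He also showed that those satisfying an additional invariant-measure condition are always Meyer subsets \cite{Mac3}. In \cite{Mac2} he suggested that uniform approximate lattices in non-linear groups might be understood through the bounded cohomology of the ambient group.

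In this paper we prove a structure theorem of that kind with no assumption on the group or on the approximate lattice. Locally compact groups are second countable unless we say otherwise (see Remark \ref{sigma}). Given an orthogonal representation $\rho$ of $G$ on a Euclidean space $V$, a \emph{cocycle} is a map $\omega:G\times G\to V$ with
\begin{equation}\label{cocycle}
\rho(x)\omega(y,z)-\omega(xy,z)+\omega(x,yz)-\omega(x,y)=0 .
\end{equation}
We call it \emph{normalised} if $\omega(e,x)=\omega(x,e)=\omega(x,x^{-1})=0$ for all $x$.

\begin{definition}\label{twisted}
A \emph{twisted cut-and-project scheme} over $G$ consists of:
\begin{enumerate}
\item a locally compact group $H$ and a closed normal subgroup $V$ which is a Euclidean space, such that the conjugation action $\Ad$ of $H$ on $V$ has as its image a compact subgroup of $O(V)$;
\item a continuous homomorphism $\rho:G\to\Ad(H)$ and a bounded continuous normalised cocycle $\omega:G\times G\to V$;
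\item a lattice $\tilde\Gamma$, projecting injectively to $G$, in the group
$$G\times_\omega H:=\{(g,h)\in G\times H:\rho(g)=\Ad(h)\}$$
with the law $(g,h)(g',h')=\big(gg',\,(-\omega(g,g'))\cdot hh'\big)$.
\end{enumerate}
A \emph{window} is a symmetric relatively compact neighbourhood $W\subset H$ of the ball $\{v\in V:|v|\le\|\omega\|_\infty\}$. The projection $P(W)$ of $\tilde\Gamma\cap(G\times W)$ to $G$ is a \emph{twisted model set} of $G$.
\end{definition}

We write $V$ additively, and $v\cdot h$ denotes the product in $H$. For $V=0$ we get back the usual model sets. We denote by $G_\L$ the closure of $\langle\L\rangle$ in $G$.

\begin{theorem}[Meyer theorem for locally compact groups]\label{main}
Let $\L$ be an approximate lattice in a locally compact group $G$. Then $G_\L$ has finite co-volume in $G$, and $\L$ is contained in and commensurable to a twisted model set of $G_\L$. The scheme can be chosen so that $\tilde\Gamma$ projects onto $\langle\L\rangle$, the kernel of $\rho$ is open, and $\rho$ and $\omega$ factor through the quotient of $G_\L$ by its amenable radical.
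\end{theorem}

When $G$ is amenable we get $\omega=0$, which is Machado's theorem. In general the converse holds, and the twist is exactly the obstruction to Meyer's theorem.

\begin{theorem}\label{converse}
Every twisted model set of $G$ is an approximate lattice in $G$. It is a Meyer subset if and only if the class of $\omega$ in the continuous bounded cohomology group $\Hcb(G;V)$ is zero.
\end{theorem}

Thus, up to commensurability, the approximate lattices of $G$ are precisely the twisted model sets of its closed subgroups of finite co-volume. This gives several criteria.

\begin{corollary}\label{criteria}
An approximate lattice $\L\subset G$ is contained in and commensurable to a model set in each of the following cases:
\begin{enumerate}
\item $\Hcb(G_\L;V)=0$ for every finite-dimensional orthogonal representation $V$ of $G_\L$ with open kernel;
\item $\Hcb(G;\mathcal H)=0$ for every continuous unitary representation of $G$ on a separable Hilbert space $\mathcal H$;
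\item $G_\L$ is compactly generated, has trivial amenable radical and has no infinite discrete quotient.
\end{enumerate}
\end{corollary}

Case (2) includes every extension of an amenable group by a finite product of simply connected almost simple groups of rank at least two over local fields, none of them real of Hermitian type. This follows from \cite[Thm.~1.4]{MS}, \cite[Thm.~14]{BM} and \cite[Cor.~7.5.10]{Mon}. For these groups the answer to \cite[Question~1]{Mac1} is therefore positive, whatever the amenable kernel and the characteristic. Case (3) applies when $\L$ generates a dense subgroup of a non-discrete, non-amenable, compactly generated simple group. It is close to Hrushovski's result on strictly dense approximate subgroups of abstractly semi-simple groups \cite[\S6]{Hru}.

The counter-examples to Meyer's theorem in \cite{Hru,Mac2} live in groups with non-trivial amenable radical, and one might expect this to be necessary. It is not. Let $T_d$ be the $d$-regular tree and $\Aut(T_d)^+$ its group of type-preserving automorphisms, which is simple \cite{Tits}.

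\begin{theorem}\label{tree}
For every $d\ge3$, the group $\Aut(T_d)^+$ contains a uniform approximate lattice that is not commensurable to a model set.
\end{theorem}

Finite-dimensional continuous orthogonal representations of $\Aut(T_d)^+$ are trivial, and $\Hcb(\Aut(T_d)^+;\R)=0$ by \cite[Thm.~1]{BuM}. So $G_\L$ cannot be replaced by $G$ in the conclusion about twisted model sets in Theorem \ref{main}, nor in cases (1) and (3) of Corollary \ref{criteria}. We do not determine which classes occur for a given group. For linear groups \cite{Mac2} gives finer information on this point.

Our starting point is Hrushovski's quasi-model theorem. It attaches to $\L$ a bounded cocycle on the abstract group $\Gamma=\langle\L\rangle$ and a homomorphism from $\Gamma$ to a locally compact group $L$. The image of $\Gamma$ in $G_\L\times L$ need not be discrete. We show that it still has two features of a lattice: its closure has finite co-volume, and it acts amenably on amenable $(G_\L\times L)$-spaces. An argument modelled on the splitting theorem of Burger and Monod \cite[Thm.~16]{BM} then divides the cocycle between $G_\L$ and $L$. The part coming from $L$ is absorbed by changing the group law of the internal space, and what remains is $\omega$.

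\subsection*{Structure of the paper}
Section \ref{prelim} collects lemmas on co-volume and the results we quote. Theorem \ref{converse} is proved in Section \ref{sec-twisted}. Section \ref{sec-quasi} studies quasi-models of approximate lattices, and Section \ref{sec-split} contains the proofs of Theorem \ref{main} and Corollary \ref{criteria}. Section \ref{sec-tree} deals with trees.

\section{Preliminaries}\label{prelim}

Haar measures are left invariant, and \emph{bounded} means relatively compact. Sections of quotient maps are chosen Borel and locally bounded. All powers of an approximate lattice are locally finite. We use two facts from \cite[Prop.~3.5 and~3.13]{Mac1}. First, $\L$ is a Meyer subset if and only if some power of $\L$ has a good model. Second, if an approximate lattice in $G$ has a good model with dense image in $H$, then the graph of this model is a lattice in $G\times H$.

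\subsection{Co-volume}
The counting arguments below are in the spirit of \cite[App.~A]{Hru}.

\begin{lemma}\label{packing}
Let $X$ be a locally compact group with Haar measure $\mu$, and let $\Sigma\subset X$. For $A\subset X$ put $N(A):=\sup_{x\in X}|\Sigma\cap Ax|$. Suppose that $N(U)<\infty$ for some compact neighbourhood $U$ of $e$, and that $X=\Sigma\mathcal D$ with $\mu(\mathcal D)<\infty$. Let $M$ be a closed subgroup containing $\Sigma$. Then $M$ has finite co-volume in $X$, and every Borel set $A\subset M$ with $N(A)<\infty$ has finite Haar measure in $M$.
\end{lemma}

\begin{proof}
The set $\Sigma$ is countable, and every Borel set $A\subset X$ satisfies
\begin{equation}\label{pack}
\mu(A)\le\sum_{s\in\Sigma}\mu(s^{-1}A\cap\mathcal D)\le N(A)\,\mu(\mathcal D).
\end{equation}
Let $S$ be a section of $M\backslash X$. Under the identification $X=M\times S$ we have $\mu=\mu_M\otimes\nu$ for a non-zero measure $\nu$ on $S$. For $A\subset M$, $m\in M$ and $x\in X$ we have $N(AmSx)\le N(A)$, because a right translate of $S$ meets $M$ only once. Hence
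$$\mu_M(A)\,\Delta_M(m)\,\nu(S)\,\Delta_X(x)\le N(A)\,\mu(\mathcal D),$$
where $\Delta_M$ and $\Delta_X$ are the modular functions. This gives the last assertion. Taking $A=U\cap M$, we see that $\nu(S)<\infty$ and that both modular functions are bounded above, hence trivial. So $\nu$ is a finite invariant measure on $M\backslash X$.
\end{proof}

\begin{lemma}\label{greedy}
If $\Sigma\ni e$ is a symmetric locally finite subset of $G$, then there is a Borel set $A$ with $AA^{-1}\cap\Sigma=\{e\}$ and $\Sigma A=G$.
\end{lemma}

\begin{proof}
Cover $G$ by open sets $U_1,U_2,\dots$ with $U_nU_n^{-1}\cap\Sigma=\{e\}$. Put $A_n:=U_n\setminus\Sigma(A_1\cup\dots\cup A_{n-1})$ and $A:=\bigcup_nA_n$.
\end{proof}

\begin{lemma}\label{closure}
Let $\L$ be an approximate lattice in $G$.
\begin{enumerate}
\item $G_\L$ has finite co-volume in $G$, and $\L$ is an approximate lattice in $G_\L$.
\item Any uniformly discrete approximate subgroup $\L'\supset\L$ is commensurable to $\L$.
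\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{packing} applies to $\Sigma=\L$, and $N(A)\le1$ whenever $AA^{-1}\cap\L^2=\{e\}$. Together with Lemma \ref{greedy} it gives $G_\L=\L^2A$ with $A$ of finite measure in $G_\L$. Since $\L^2\subset\L F$ for a finite set $F\subset\langle\L\rangle$, this proves (1).

For (2), let $F\subset\L'$ be maximal such that $xy^{-1}\notin\L^2$ for distinct $x,y\in F$. Let $U$ be a neighbourhood of $e$ with $UU^{-1}\cap\L'^4=\{e\}$. The sets $xU$, $x\in F$, are disjoint and $N(FU)\le1$. So $F$ is finite by \eqref{pack}. By maximality $\L'\subset\L^2F$, and we conclude by taking inverses.
\end{proof}

\begin{remark}\label{sigma}
Suppose that $G$ is only $\sigma$-compact. Then $\langle\L\rangle$ is countable, so the Kakutani--Kodaira theorem gives a compact normal subgroup $K$ meeting it trivially with $G/K$ second countable. By \eqref{pack} and Lemma \ref{greedy}, the image of $\L$ is an approximate lattice in $G/K$. It is a Meyer subset if and only if $\L$ is. In this way our results also cover the $\sigma$-compact amenable groups of \cite[Thm.~1.7]{Mac1}.
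\end{remark}

\subsection{Bounded cohomology and boundaries}
The group $\Hcb(G;V)$ is the space of bounded continuous cocycles modulo the coboundaries
$$d\theta(x,y):=\theta(x)+\rho(x)\theta(y)-\theta(xy)$$
of bounded continuous maps $\theta$. Cocycles $\omega$ correspond to equivariant homogeneous cocycles $\Omega:G^3\to V$ through $\omega(x,y)=\Omega(e,x,xy)$. Every class has an alternating homogeneous representative, and the corresponding $\omega$ is normalised. See \cite{Mon}.

A non-singular action of $G$ on a standard probability space $Z$ is \emph{amenable} if there is a $G$-equivariant conditional expectation $L^\infty(G\times Z)\to L^\infty(Z)$. Amenability is preserved by products of actions, and by pulling back along a quotient map with amenable kernel \cite{AEG}. If a countable group $\Gamma$ acts amenably on $Z$, then there are Borel maps $m_n:Z\to\Prob(\Gamma)$ such that
\begin{equation}\label{reiter}
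\|\gamma m_n(z)-m_n(\gamma z)\|_1\to0\quad\text{for all $\gamma\in\Gamma$ and almost all $z$}
\end{equation}
(see \cite[\S3.2]{ADR}). The next theorem is due to Burger and Monod \cite{BM} for compactly generated groups.

\begin{theorem}[Kaimanovich \cite{Kai}]\label{boundary}
Every locally compact group $G$ has an amenable action on a standard probability space $B$ with the following property. Every equivariant measurable map from $B\times B$ to a separable Hilbert space, on which $G$ acts continuously by linear isometries, is essentially constant.
\end{theorem}

We call such a space a \emph{strong boundary}.

\subsection{The quasi-model theorem}
A second proof of the following result is given in \cite[\S3]{KP}.

\begin{theorem}[Hrushovski {\cite[Thm.~4.2]{Hru}}]\label{hrushovski}
Let $\L$ be an approximate subgroup. There are a locally compact group $H$ (not necessarily second countable), a compact symmetric conjugation-invariant set $C\subset H$ and a map $f:\langle\L\rangle\to H$ such that:
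\begin{enumerate}
\item $f(x)f(y)f(xy)^{-1}\in C$ for all $x,y$;
\item $f(\L)$ is bounded, and the preimage of every compact set lies in a power of $\L$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{rigid}
Let $C$ be a compact conjugation-invariant subset of a locally compact group $H$, and let $A$ be the closure of $\langle C\rangle$. Then $A$ has a compact subgroup, normal in $H$, with quotient $\R^a\times\Z^b$.
\end{lemma}

\begin{proof}
The group $A$ is compactly generated, and its elements with bounded conjugacy class are dense. In a compactly generated group such elements form a closed subgroup \cite[Thm.~2.8]{Cor}. So all conjugacy classes of $A$ are bounded. By \cite{Usa}, $A$ has a compact normal subgroup with quotient $\R^a\times\Z^b$. It is the largest compact subgroup of $A$, so it is normal in $H$.
\end{proof}

\section{Twisted model sets}\label{sec-twisted}

We prove Theorem \ref{converse}. Fix a twisted scheme, and put $E:=G\times_\omega H$ and $D:=\{v\in V:|v|\le\|\omega\|_\infty\}$. The inverse of $(g,h)\in E$ is $(g^{-1},h^{-1})$. The projection $E\to G$ is onto, and its kernel is identified with $H_1:=\ker\Ad$. The lattice $\tilde\Gamma$ is the graph of a map $f:\Gamma\to H$ defined on a subgroup of $G$. We have $P(W)=f^{-1}(W)$ and
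$$f(x)f(y)=\omega(x,y)\cdot f(xy),\qquad f(x^{-1})=f(x)^{-1},\qquad \Ad f(x)=\rho(x).$$

\begin{lemma}\label{is-lattice}
For every compact $Q\subset H$, the set $f^{-1}(Q)$ is locally finite and is covered by finitely many left translates of $P(W)$. Moreover $P(W)$ is an approximate lattice.
\end{lemma}

\begin{proof}
Local finiteness holds because $\tilde\Gamma$ is discrete and closed. Take a neighbourhood $U$ of $e$ in $H$ with $DU^{-1}U\subset W$. If $f(x)$ and $f(y)$ lie in one left translate of $U$, then $x^{-1}y\in P(W)$. This gives the covering. Since $f(P(W)^2)\subset DW^2$, the set $P(W)$ is a uniformly discrete approximate subgroup.

By the open mapping theorem there is a compact set $Q\subset H$ with $\Ad(Q)=\Ad(H)$. Let $U_1$ be a compact neighbourhood of $e$ in $H_1$, and let $W'$ be a window containing $DQU_1(QU_1)^{-1}$. Apply Lemma \ref{greedy} to $\Sigma=P(W')$ to get a set $A$, and put $\tilde A:=E\cap(A\times QU_1)$. Then $\tilde A\tilde A^{-1}\cap\tilde\Gamma$ is trivial, so $\tilde A$ has finite Haar measure. The fibre of $\tilde A$ over any point of $A$ contains a left translate of $U_1$. By Weil's formula $A$ has finite measure. Finally $G=P(W')A$, and $P(W')\subset P(W)F$ for a finite set $F$.
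\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
Put $\L:=P(W)$. If $\omega=d\theta$ with $\theta$ bounded, then $f_0(x):=(-\theta(x))\cdot f(x)$ is a homomorphism. By Lemma \ref{is-lattice}, the preimage under $f_0$ of a large compact symmetric neighbourhood of $e$ is an approximate subgroup commensurable to $\L$. It has a good model, so $\L$ is a Meyer subset.

Conversely, suppose that $\L$ is a Meyer subset. Put $\Gamma_0:=\langle\L\rangle$, and let $\phi:\Gamma_0\to J$ be a good model of a power of $\L$. Dividing by a small compact normal subgroup of the closure of the image, we may take $J$ second countable. The map $f\bmod V$ is a homomorphism that is bounded on $\L$. So we may replace $\phi$ by $(\phi,f\bmod V)$, and $J$ by the closure of the image. Then $\phi$ has dense image, and $\pi\circ\phi=f\bmod V$ for a continuous homomorphism $\pi:J\to H/V$.

We identify $\Gamma_0$ with the graph of $\phi$, a lattice in $G\times J$. By density it has a Borel fundamental domain $\mathcal D$ inside $G\times Q$, for some compact $Q\subset J$. Let $\sigma:H/V\to H$ be a section. For $y=(g,j)=\delta\,(k,q)$ with $\delta\in\Gamma_0$ and $(k,q)\in\mathcal D$, define
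$$\Phi(y):=(-\omega(\delta,k))\cdot f(\delta)\,\sigma(\pi(q))\in H.$$
The image of $\Phi(y)$ in $H/V$ is $\pi(j)$. By \eqref{cocycle},
\begin{equation}\label{Phi}
\Phi(\gamma y)=(-\omega(\gamma,g))\cdot f(\gamma)\,\Phi(y)\qquad(\gamma\in\Gamma_0).
\end{equation}
For $x\in G$ write $yx:=(gx,j)$ and put $u(y,x):=\Phi(yx)\Phi(y)^{-1}\in V$.

The map $u$ is bounded. Indeed, let $\delta$ and $\delta'$ be the $\Gamma_0$-components of $y$ and $yx$. Then $\phi(\delta^{-1}\delta')\in QQ^{-1}$, so $\delta^{-1}\delta'$ lies in a fixed power of $\L$. Hence $\Phi(y)^{-1}\Phi(yx)$ lies in a fixed compact subset of $V$, and $u(y,x)$ is a conjugate of it.

By \eqref{Phi} we have $u(\gamma y,x)=\rho(\gamma)u(y,x)-\omega(\gamma,gx)+\omega(\gamma,g)$. With \eqref{cocycle}, this shows that the bounded map
$$\theta(y,x):=\rho(g)^{-1}\big(u(y,x)+\omega(g,x)\big)$$
is $\Gamma_0$-invariant in $y$. Since $u(y,xx')=u(y,x)+u(yx,x')$, another use of \eqref{cocycle} gives
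$$\theta(y,x)+\rho(x)\theta(yx,x')-\theta(y,xx')=\omega(x,x').$$
Integrate in $y$ against the invariant probability measure on $\Gamma_0\backslash(G\times J)$. We obtain $\omega=d\bar\theta$ with $\bar\theta:G\to V$ bounded and Borel. Averaging the identity $\bar\theta(x)=\omega(x,x')+\bar\theta(xx')-\rho(x)\bar\theta(x')$ in $x'$ against a compactly supported continuous density shows that $\bar\theta$ is continuous. So the class of $\omega$ is zero.
\end{proof}

\section{Quasi-models of approximate lattices}\label{sec-quasi}

In this section $\L$ is an approximate lattice in $G$, with $G=\L\F$ and $\F$ of finite measure, and $\Gamma:=\langle\L\rangle$.

\subsection{Euclidean quasi-models}

\begin{definition}
A \emph{Euclidean quasi-model} of $\L$ consists of a locally compact group $H$, a closed normal subgroup $V$ which is a Euclidean space on which $H$ acts orthogonally, and a map $f:\Gamma\to H$ with $f(e)=e$, such that:
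\begin{enumerate}
\item[(Q1)] $c(x,y):=f(x)f(y)f(xy)^{-1}$ is a bounded map into $V$;
\item[(Q2)] $f(\L)$ is bounded, and the preimage of every compact set lies in a power of $\L$;
\item[(Q3)] the induced homomorphism $\tau:\Gamma\to L:=H/V$ has dense image.
\end{enumerate}
\end{definition}

We write $\rho$ for the action of $L$ on $V$, and also for the action of $\Gamma$ through $\tau$. Then $c$ is a bounded cocycle on $\Gamma$. The elements $f(x)^{-1}f(y)$ and $f(x)f(y)^{-1}$ differ from $f(x^{-1}y)$ and $f(xy^{-1})$ by vectors of norm at most $\|c\|_\infty$.

The next two statements are variants of results in \cite[\S5]{Hru} and \cite[Lem.~2.8]{Mac3}. We give proofs that avoid passing to a subgroup of finite index.

\begin{lemma}\label{exists}
$\L$ has a Euclidean quasi-model.
\end{lemma}

\begin{proof}
Start from Theorem \ref{hrushovski}. We may assume that $f(\L)\cup C$ generates a dense subgroup of $H$, so that $H$ is compactly generated. Dividing by compact normal subgroups preserves (1) and (2). So by Kakutani--Kodaira and Lemma \ref{rigid} we may assume that $H$ is second countable and that $A:=\overline{\langle C\rangle}$ is $\R^a\times\Z^b$.

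The action of $H$ on $A$ extends linearly to $V:=\R^{a+b}$. It preserves the compact spanning set $C$, hence some inner product. The group $H$ embeds as a closed subgroup in $(V\rtimes H)/\{(-v,v):v\in A\}$, which contains $V$ as a closed normal subgroup. In this larger group (Q1) and (Q2) hold. It remains to reset $f(e)=e$ and to restrict to the preimage of $\overline{\tau(\Gamma)}$.
\end{proof}

From now on we fix a Euclidean quasi-model with $\dim V$ minimal, and a section $\sigma:L\to H$ with $\sigma(e)=e$.

\begin{proposition}\label{dense}
There is a compact set $Q\subset H$ with $H=f(\Gamma)Q$.
\end{proposition}

\begin{proof}
Define $b:\Gamma\to V$ by $f(x)=b(x)\cdot\sigma(\tau(x))$. As long as $\tau(x)$ and $\tau(y)$ stay in a given compact set,
\begin{equation}\label{b}
b(xy)=b(x)+\rho(x)b(y)+O(1).
\end{equation}
Let $U$ be a compact symmetric neighbourhood of $e$ in $L$, and put $\Xi:=\tau^{-1}(U)$ and $S:=b(\Xi)$. If $U'\subset L$ is compact, then (Q3) gives a finite set $F$ with $\tau^{-1}(U')\subset\Xi F$. By \eqref{b}, the set $b(\tau^{-1}(U'))$ therefore lies within bounded distance of $S$. Applying this to $U'U$, we find $r(U')<\infty$ such that
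\begin{equation}\label{S}
\operatorname{dist}\big(b(x)+\rho(x)s,\,S\big)\le r(U')\qquad(\tau(x)\in U',\ s\in S).
\end{equation}

Consider the convex cone $P:=\{u\in V:\sup_{s\in S}\langle s,u\rangle<\infty\}$. It is $\rho(\Gamma)$-invariant by \eqref{S}. So its relative interior is invariant under the compact group $K:=\overline{\rho(\Gamma)}$, and by averaging it contains a $K$-fixed vector $u_0$. For $x\in\Xi$, \eqref{b} gives $\langle b(x),-u_0\rangle=\langle b(x^{-1}),u_0\rangle+O(1)$. Thus $-u_0\in P$. Then $0$ is in the relative interior of $P$, so $P$ is a subspace. It is normal in $H$, and the orthogonal projection of $S$ to $P$ is bounded.

Suppose that $f(x)$ ranges over a set that is bounded modulo $P$. Then $\tau(x)$ is bounded, so $b(x)$ is bounded modulo $P$ and has bounded projection to $P$. Hence $f(x)$ is bounded. This shows that $f\bmod P$ is again a Euclidean quasi-model, and by minimality $P=0$.

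We deduce that $S$ is relatively dense in $V$. If not, take $p_n\in V$ with $r_n:=\operatorname{dist}(p_n,S)\to\infty$, and $x_n\in\Xi$ with $|p_n-b(x_n)|\le r_n+1$. Put $q_n:=\rho(x_n)^{-1}(p_n-b(x_n))$. For $s\in S$, \eqref{S} gives
$$|s-q_n|=|b(x_n)+\rho(x_n)s-p_n|\ge r_n-r(U)\ge|q_n|-r(U)-1.$$
A limit point $u$ of $q_n/|q_n|$ then satisfies $\langle s,u\rangle\le r(U)+1$ for all $s\in S$. This contradicts $P=0$.

Now let $h\in H$. By (Q3) there is $x$ with $f(x)^{-1}h=v\cdot\sigma(l)$, where $v\in V$ and $l\in U$. Choose $y\in\Xi$ with $b(y)$ at bounded distance from $v$. Then $f(xy)^{-1}h$ lies in a fixed compact set.
\end{proof}

\subsection{Finite co-volume and amenability}
Put $Y:=G\times L$. We view $\Gamma$ as a subgroup of $Y$ through $\gamma\mapsto(\gamma,\tau(\gamma))$, and we denote its closure by $M$.

\begin{proposition}\label{covolume}
There is a compact set $Q'\subset H$ such that for every $(g,h)\in G\times H$, some $\gamma\in\Gamma$ satisfies $\gamma^{-1}g\in\F$ and $f(\gamma)^{-1}h\in Q'$. Moreover $M$ has finite co-volume in $Y$.
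\end{proposition}

\begin{proof}
Choose $x\in\Gamma$ with $f(x)^{-1}h\in Q$, and then $\lambda\in\L$ with $\lambda^{-1}x^{-1}g\in\F$. Since $f(\L)$ is bounded, $\gamma=x\lambda$ works.

Let $\Sigma\subset G\times H$ be the graph of $f$. We have just shown that $G\times H=\Sigma(\F\times Q')$. If $(x,f(x))$ and $(y,f(y))$ lie in one right translate of a given compact set, then $xy^{-1}$ and $f(xy^{-1})$ are bounded. By (Q2), $xy^{-1}$ then lies in a fixed finite set. So Lemma \ref{packing} applies to $\Sigma$ and to the preimage of $M$ in $G\times H$.
\end{proof}

The next proof adapts the classical argument that subexponential growth implies amenability.

\begin{proposition}\label{amenable}
If $Y$ acts amenably on $Z$, then so does the discrete group $\Gamma$.
\end{proposition}

\begin{proof}
Let $U$ be a compact neighbourhood of $e$ in $M$. For $m=(g,l)\in M$ the set $\Gamma(m):=\{\gamma\in\Gamma:\gamma^{-1}m\in U\}$ is non-empty. For $\gamma\in\Gamma(m)$ put
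$$v(m,\gamma):=f(\gamma)\,\sigma(\tau(\gamma)^{-1}l)\,\sigma(l)^{-1}\in V.$$
If $\gamma,\gamma'\in\Gamma(m)$ and $|v(m,\gamma)-v(m,\gamma')|\le1$, then $\gamma^{-1}\gamma'$ and $f(\gamma)^{-1}f(\gamma')$ lie in fixed compact sets. So $\gamma^{-1}\gamma'$ lies in a fixed finite set. Hence the number of $\gamma\in\Gamma(m)$ with $|v(m,\gamma)|\le r$ grows at most polynomially in $r$. For $\varepsilon>0$ we may therefore define $\kappa_\varepsilon(m)\in\Prob(\Gamma)$ by giving each $\gamma\in\Gamma(m)$ a mass proportional to $e^{-\varepsilon|v(m,\gamma)|}$.

For $\delta\in\Gamma$ we have $\Gamma(\delta m)=\delta\Gamma(m)$ and
$$v(\delta m,\delta\gamma)=\rho(\delta)v(m,\gamma)-c(\delta,\gamma)+w,\qquad w:=f(\delta)\sigma(l)\sigma(\tau(\delta)l)^{-1}.$$
The vector $w$ does not depend on $\gamma$. Consequently
$$\|\delta\kappa_\varepsilon(m)-\kappa_\varepsilon(\delta m)\|_1\le e^{2\varepsilon(\|c\|_\infty+|w|)}-1,$$
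which tends to $0$ with $\varepsilon$. Composing with a Borel $M$-equivariant map $Y\to M$, we obtain maps $\kappa_\varepsilon:Y\to\Prob(\Gamma)$ with the same asymptotic equivariance.

For $\psi\in L^\infty(\Gamma\times Z)$, take the weak-$*$ limit in $L^\infty(Y\times Z)$ of the functions $(y,z)\mapsto\sum_\gamma\kappa_{1/n}(y)(\gamma)\psi(\gamma,z)$ along a fixed free ultrafilter. This defines a map that is positive, unital, $L^\infty(Z)$-linear and $\Gamma$-equivariant. Composing it with a $Y$-equivariant conditional expectation $L^\infty(Y\times Z)\to L^\infty(Z)$ proves the proposition.
\end{proof}

\section{Proof of the structure theorem}\label{sec-split}

By Lemma \ref{closure} we may and do assume that $G=G_\L$. We keep the notation of Section \ref{sec-quasi}, and we write $R$ for the amenable radical of $G$.

\subsection{Splitting the defect}

\begin{proposition}\label{split}
There is a $\rho(\Gamma)$-invariant subspace $V_1\subset V$ on which the action of $\Gamma$ extends to a continuous representation $\rho_1$ of $G/R$, and there is a decomposition
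$$c(x,y)=\omega(x,y)+\omega'(\tau(x),\tau(y))+d\theta(x,y)\qquad(x,y\in\Gamma).$$
Here $\omega$ is a bounded continuous normalised cocycle on $G/R$ with values in $V_1$, $\omega'$ is a bounded continuous normalised cocycle on $L$ with values in $V$, and $\theta:\Gamma\to V$ is bounded.
\end{proposition}

\begin{proof}
Let $(B,\nu)$ and $(B',\nu')$ be strong boundaries of $G/R$ and $L$, and put $Z:=B\times B'$. The group $Y$ acts amenably on $Z$. By Proposition \ref{amenable} there are maps $m_n:Z\to\Prob(\Gamma)$ as in \eqref{reiter}.

\begin{claim}\label{ergodic}
Every bounded measurable $\Gamma$-equivariant map $t:B^2\times B'^2\to V$ is essentially constant.
\end{claim}

The action of $Y$ on $L^\infty$ is weak-$*$ continuous, and $M$ acts continuously on $V$ through $L$. So $t$ is $M$-equivariant. Let $\mathcal H$ be the Hilbert space of $M$-equivariant maps $Y\to V$ that are square integrable on $M\backslash Y$, with $Y$ acting by right translations. By Proposition \ref{covolume}, the formula $T(\zeta)(y):=t(y\zeta)$ defines a bounded $Y$-equivariant map $T:B^2\times B'^2\to\mathcal H$. View it as a $G$-equivariant map $B^2\to L^2(B'^2;\mathcal H)$. Its values are $R$-invariant, so it is constant by Theorem \ref{boundary}. In the same way $T$ does not depend on the variables in $B'^2$. So $T$ is constant, and by Fubini's theorem so is $t$. This proves the claim.

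\emph{Step 1: extending the cocycle.} Let $a:\Gamma^3\to V$ be a bounded alternating homogeneous cocycle in the class of $c$, and extend it multilinearly to $\Prob(\Gamma)^3$. Consider the probability space $B^4\times B'^4$ with coordinates $\xi_0,\dots,\xi_3,\xi'_0,\dots,\xi'_3$. By a \emph{symbol} we mean either an element $\gamma\in\Gamma$ or one of the pairs $z_{ij}:=(\xi_i,\xi'_j)$, which we abbreviate to $ij$. Let $m_n(\gamma)$ be the Dirac mass at $\gamma$. For symbols $p,q,r$, define
$$[p,q,r]:=\lim_n a\big(m_n(p),m_n(q),m_n(r)\big)\in L^\infty(B^4\times B'^4;V),$$
the limit being a weak-$*$ limit along a fixed free ultrafilter.

The bracket is a uniformly bounded alternating cocycle on the set of symbols. It depends only on the coordinates occurring in $p,q,r$. It is compatible with permutations of the $\xi_i$ and with permutations of the $\xi_j'$. By \eqref{reiter}, translating all the coordinates and all the symbols from $\Gamma$ by an element $\delta\in\Gamma$ multiplies it by $\rho(\delta)$. Putting $\varphi(p,q):=[e,p,q]$, we get an antisymmetric function with
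$$[p,q,r]=\varphi(p,q)+\varphi(q,r)+\varphi(r,p).$$

\emph{Step 2: separating the variables.} By Claim \ref{ergodic}, $[00,10,11]$ is a constant $k$. Permuting coordinates, we get $[ij,i'j,i'j']=k$ whenever $i\ne i'$ and $j\ne j'$. In the cocycle identity
$$[10,11,01]-[00,11,01]+[00,10,01]-[00,10,11]=0,$$
the four brackets are therefore $-k,\ k,\ -k,\ k$. So $k=0$. This means that
\begin{equation}\label{elbow}
\varphi(ij,i'j')=\varphi(ij,i'j)+\varphi(i'j,i'j')=\varphi(ij,ij')+\varphi(ij',i'j').
\end{equation}
Summing the second equality over $(i,i')=(0,1),(1,2),(2,0)$ gives $[0j,1j,2j]=[0j',1j',2j']$. Hence this function depends only on $(\xi_0,\xi_1,\xi_2)$, and we call it $\alpha$. Likewise $[i0,i1,i2]$ is a function $\beta(\xi'_0,\xi'_1,\xi'_2)$. Both are bounded alternating $\Gamma$-equivariant cocycles. By \eqref{elbow},
\begin{align*}
\varphi(00,11)+\varphi(11,22)&=\varphi(00,10)+\varphi(10,11)+\varphi(11,21)+\varphi(21,22)\\
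&=\varphi(00,10)+\varphi(10,20)+\varphi(20,21)+\varphi(21,22),\\
\varphi(22,00)&=\varphi(22,20)+\varphi(20,00).
\end{align*}
Adding these, we find $[00,11,22]=\alpha+\beta$.

\emph{Step 3: returning to the groups.} Write $z_i:=z_{ii}$. For $\gamma_0,\gamma_1,\gamma_2\in\Gamma$ put
$$\Psi_{ij}:=[\gamma_i,\gamma_j,z_j]+[\gamma_i,z_j,z_i]=\varphi(\gamma_i,\gamma_j)-\varphi(z_i,z_j)+\varphi(\gamma_j,z_j)-\varphi(\gamma_i,z_i).$$
Then $\Psi_{ji}=-\Psi_{ij}$ and
$$a(\gamma_0,\gamma_1,\gamma_2)=\alpha+\beta+\Psi_{01}+\Psi_{12}+\Psi_{20}.$$
Integrate this identity, giving $z_0,z_1,z_2$ the independent laws $\gamma_i(\nu\otimes\nu')$. The integral of $\Psi_{ij}$ is $\eta(\gamma_i,\gamma_j)$ for a single bounded, antisymmetric, equivariant map $\eta:\Gamma^2\to V$. So the last three terms give a bounded coboundary. The first two give $\Omega(\gamma_0,\gamma_1,\gamma_2)$ and $\Omega'(\tau(\gamma_0),\tau(\gamma_1),\tau(\gamma_2))$, where
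\begin{align*}
\Omega(g_0,g_1,g_2)&:=\int\alpha\,d(g_0\nu\otimes g_1\nu\otimes g_2\nu),\\
\Omega'(l_0,l_1,l_2)&:=\int\beta\,d(l_0\nu'\otimes l_1\nu'\otimes l_2\nu').
\end{align*}
These are bounded alternating $\Gamma$-equivariant cocycles on $(G/R)^3$ and $L^3$. They are continuous, because the orbit maps of $\nu$ and $\nu'$ are norm continuous. By density $\Omega'$ is $L$-equivariant.

Let $V_1$ be the span of the values of $\Omega$. For $\gamma\in\Gamma$ we have $\rho(\gamma)\Omega(g_0,g_1,g_2)=\Omega(\gamma g_0,\gamma g_1,\gamma g_2)$, and the right-hand side extends continuously to all $\gamma\in G/R$. Since $\Gamma$ is dense, $\rho|_{V_1}$ extends to a continuous representation $\rho_1$ of $G/R$ for which $\Omega$ is equivariant. We take for $\omega$ and $\omega'$ the inhomogeneous forms of $\Omega$ and $\Omega'$.
\end{proof}

\subsection{Building the scheme}

\begin{proof}[Proof of Theorem \ref{main}]
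Take $V_1,\rho_1,\omega,\omega',\theta$ from Proposition \ref{split}.

\emph{The representation.} The group $G/R$ has no non-trivial amenable closed normal subgroup. By the Gleason--Yamabe theorem, its identity component is thus a semi-simple Lie group without compact factors. Such a group has no non-trivial finite-dimensional orthogonal representation. So $\rho_1$ factors through a totally disconnected group, and its kernel is open because $O(V_1)$ has no small subgroups. In particular $\rho_1(G)=\rho_1(\Gamma)$.

Let $\rho_2$ be the action of $L$ on $V_1$, and let $K$ be the closure of $\rho_2(L)$. We have $\rho_1(G)\subset\rho_2(L)$. The map $(g,l)\mapsto\rho_1(g)^{-1}\rho_2(l)$ descends to $M\backslash Y$. It sends the invariant probability measure to a measure on $K$ that is carried by $\rho_2(L)$ and is right invariant under this dense subgroup. That measure is the Haar measure of $K$. Hence $\rho_2(L)$ has full measure, and $\rho_2(L)=K$ is compact.

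\emph{The internal group.} Let $H'$ be the space $H$ with the new law
$$h*h':=(-\omega'(hV,h'V))\cdot hh'.$$
Since $\omega'$ is a continuous normalised cocycle, $H'$ is a locally compact group. It contains $V$ as a closed normal subgroup, with the same action as before. So $V_1$ is normal in $H'$, and $H'$ acts on it through $K$.

Put $f'(x):=(-\theta(x))\cdot f(x)$. This map still satisfies (Q2), and Proposition \ref{split} gives
$$f'(x)*f'(y)=\omega(x,y)\cdot f'(xy).$$
Therefore the graph $\tilde\Gamma$ of $f'$ is a subgroup of the group $E:=G\times_\omega H'$ formed with $V_1$ and $\rho_1$. It is discrete by (Q2).

\emph{The lattice.} The second coordinate of $(\gamma,f'(\gamma))^{-1}(g,h)$, computed in $E$, differs from the element $f(\gamma)^{-1}h$ of $H$ by a uniformly bounded vector of $V$. By Proposition \ref{covolume} we get $E=\tilde\Gamma\mathcal D$, where $\mathcal D:=E\cap(\F\times Q'')$ and $Q''$ is compact. Each fibre of $\mathcal D$ over $\F$ lies in a left translate of one fixed compact subset of $\ker(E\to G)$. So $\mathcal D$ has finite measure by Weil's formula, and $\tilde\Gamma$ is a lattice by Lemma \ref{packing}.

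Finally, if $W$ is a window containing $f'(\L)$, then (Q2) gives $\L\subset P(W)\subset\L^n$ for some $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{criteria}]
Here $G$ is again the original ambient group. Case (1) is immediate from Theorems \ref{main} and \ref{converse}. Since $G_\L$ has finite co-volume, $L^2$-induction embeds $\Hcb(G_\L;V)$ into the second continuous bounded cohomology of $G$ with coefficients in the induced representation (\cite[Cor.~11]{BM} and \cite{Kai}). So (2) reduces to (1).

For (3) we adapt the commutator argument of \cite[\S6]{Hru}. Take the scheme given by Theorem \ref{main}, write $\tilde\Gamma$ as the graph of $f:\Gamma\to H$, and put $\tau:=f\bmod V$. Suppose first that the graph of $\tau$ is discrete. Then the preimage under $\tau$ of a large compact symmetric neighbourhood of $e$ is a uniformly discrete approximate subgroup that contains $\L$ and has a good model. By Lemma \ref{closure}(2), $\L$ is a Meyer subset.

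Otherwise there are $z_n\in\Gamma\setminus\{e\}$ with $z_n\to e$ and $\tau(z_n)\to e$. The open normal subgroup $G_0:=\ker\rho$ has finite index in $G_\L$, and we may assume that $z_n\in G_0$. Write $f(z_n)=v_n\cdot h_n$ with $v_n\in V$ and $(h_n)$ bounded. For $\gamma\in\Gamma\cap G_0$, both $f(\gamma)$ and $h_n$ centralise $V$. So the commutators $[f(z_n),f(\gamma)]=[h_n,f(\gamma)]$ are bounded, and so is the sequence $f([z_n,\gamma])$. Thus the elements $[z_n,\gamma]$ lie in a locally finite set. They tend to $e$, so they are trivial for large $n$.

As $G_0$ is compactly generated and $\Gamma\cap G_0$ is dense in it, we have $G_\L=U\Gamma_1$ for a compact set $U$ and a finitely generated subgroup $\Gamma_1\subset\Gamma\cap G_0$. For large $n$ the element $z_n$ centralises $\Gamma_1$, so its conjugacy class in $G_\L$ is compact. By Lemma \ref{rigid} it lies in the amenable radical, a contradiction.
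\end{proof}

\section{Approximate lattices in automorphism groups of trees}\label{sec-tree}

We twist a group of the type introduced by Leary and Minasyan \cite{LM} by a counting quasi-cocycle in the style of Brooks \cite{Bro}. Twisting by quasi-cocycles is also the source of the examples in \cite{Hru,Mac2}.

\begin{proof}[Proof of Theorem \ref{tree}]
\emph{The group.} Put $n:=d-1\ge2$, and let $\alpha\in\C$ be a root of $X^2-X+n$. The ring $\OO:=\Z[\alpha]$ is a lattice in $\C$. The ideals $\alpha\OO$ and $\bar\alpha\OO$ have index $n$, and they are comaximal because $\alpha+\bar\alpha=1$. Put $u:=\alpha/\bar\alpha\neq1$ and consider the HNN extension
$$\Gamma:=\langle\,\OO,\,t\mid tzt^{-1}=uz\text{ for }z\in\bar\alpha\OO\,\rangle.$$
Let $T$ be its Bass--Serre tree and $o$ the vertex with stabiliser $\OO$. Define the height $h(\gamma o)$ to be the exponent sum of $t$ in $\gamma$. Each vertex has $n$ neighbours one level up and $n$ neighbours one level down.

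The action is faithful. Indeed, an element of the kernel is some $z\in\OO$ with $u^kz\in\OO$ for all $k\ge0$. By comaximality $z\in\bar\alpha^k\OO$, so $n^k$ divides $|z|^2$ for all $k$, and $z=0$.

Let $G$ be the closure of $\Gamma$ in $\Aut(T)$. The stabiliser $G_o$ is compact and open, $G=\Gamma G_o$, and $\rho(g):=u^{h(go)}$ is a continuous character of $G$. Replace each vertex of $T$ by an edge, one end of which carries the upward edges and the other the downward edges. The result is $T_d$. The group $G$ acts on it faithfully and properly, and its orbits on vertices are the two types. So $G$ is a closed co-compact subgroup of $\Aut(T_d)^+$. It is therefore enough to find a uniform approximate lattice in $G$ that is not a Meyer subset.

\emph{The cocycle.} Record a geodesic in $T$ as a word in the letters $\mathsf U$ (up) and $\mathsf D$ (down). For vertices $x,y$, let $S(x,y)$ be the sum of $u^{h(p)}$ over the initial vertices $p$ of all occurrences of $\mathsf{UUD}$ in the geodesic from $x$ to $y$. Put $\bar S(x,y):=S(x,y)-S(y,x)$ and $q(g):=\bar S(o,go)$. Since $\bar S(gx,gy)=\rho(g)\bar S(x,y)$, we have
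$$\omega(g,g'):=dq(g,g')=\bar S(o,go)+\bar S(go,gg'o)+\bar S(gg'o,o).$$
In this sum all occurrences cancel, except at most twelve that cross the centre of the tripod. So $\omega$ is a bounded continuous normalised cocycle with values in $V:=\C$.

The map $q$ is unbounded on $\Gamma$. Since $n\ge2$, every word is realised by a geodesic starting at $o$. Let $\gamma_ko$ be the end of a geodesic with word $(\mathsf{UUUDDUDD})^k$. Each period contains one occurrence of $\mathsf{UUD}$, which starts at height $1$. Read backwards, it contains two, which start at heights $1$ and $0$. Hence $q(\gamma_k)=k(u-u-1)=-k$.

Suppose that $\omega=d\theta$ with $\theta$ bounded and continuous. Then $\psi:=q-\theta$ is continuous and $d\psi=0$. Its restriction to the compact group $G_o$ is a homomorphism to $\C$, hence zero. So $\psi$ agrees with $g\mapsto(\rho(g)-1)\psi(t)/(u-1)$ on $\OO$ and at $t$, and therefore on $\Gamma$. This makes $q$ bounded on $\Gamma$, a contradiction. Thus the class of $\omega$ in $\Hcb(G;V)$ is non-zero.

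\emph{The scheme.} Let $H:=\C\rtimes U(1)$. The assignments $z\mapsto(z,1)$ and $t\mapsto(0,u)$ define a homomorphism $\gamma\mapsto(b(\gamma),\rho(\gamma))$ from $\Gamma$ to $H$. Put
$$f(\gamma):=\big(b(\gamma)+q(\gamma),\,\rho(\gamma)\big).$$
Then $f(x)f(y)=\omega(x,y)\cdot f(xy)$, so the graph $\tilde\Gamma$ of $f$ is a subgroup of $G\times_\omega H$. The part of $G\times_\omega H$ above $G_o$ is the open subgroup $G_o\times\C$, and $\tilde\Gamma$ meets it in the uniform lattice $\{(z,z):z\in\OO\}$. Since $G=\Gamma G_o$, the group $\tilde\Gamma$ is a uniform lattice. For $r>\|\omega\|_\infty$ the set
$$\L:=\{\gamma\in\Gamma:|b(\gamma)+q(\gamma)|\le r\}$$
is thus a twisted model set of $G$. By Theorem \ref{converse} it is an approximate lattice and not a Meyer subset.

Finally, $(b+q)(\gamma z)=(b+q)(\gamma)+\rho(\gamma)z$ for $z\in\OO$. If $r$ also exceeds the covering radius of $\OO$, it follows that $\Gamma=\L\OO$. So $G=\L G_o$, and $\L$ is uniform.
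\end{proof}

\end{document}
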